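\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\S{\mathbb S}
\def\R{\mathbb R}
\def\cD{\mathcal D}
\def\cP{\mathcal P}
\def\Om{\Omega}
\def\p{\partial}
\def\ve{\varepsilon}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Regularity in the Christoffel-Minkowski problem]{Regularity in the Christoffel-Minkowski problem\\ by a localization theorem for Hessian measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex body whose $k$-th area measure has a positive $C^\alpha$ density has a $C^{2,\alpha}$ support function, for every $k$ and in every dimension. No structure condition on the density and no initial regularity of the body are assumed. A positive continuous density gives $W^{2,p}$ regularity, and a density between two positive constants gives strict convexity. The results hold for all mixed area measures with smooth, positively curved reference bodies, and have counterparts for curvature measures. They rest on an extension of Caffarelli's localization theorem from the Monge-Amp\`ere measure to Hessian measures of every order.
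\end{abstract}

\maketitle

\section{Introduction}

Let $1\le k\le n$, and let $f$ be a positive function on $\S^n$. The Christoffel-Minkowski problem asks for a convex body $K\subset\R^{n+1}$ whose $k$-th area measure is $f\,dx$. In terms of the support function $h$ of $K$, it asks for a convex weak solution of
\begin{equation}\label{CM}
\sigma_k(\nabla^2h+hI)=\tbinom nk f\quad\text{on }\S^n .
\end{equation}
The case $k=1$ is Christoffel's problem, solved by Firey \cite{F67} and Berg \cite{B69}. Li, Wan and Wang \cite{LWW} expressed the solvability condition through the Newtonian kernel, in a form which applies to H\"older continuous $f$. The case $k=n$ is Minkowski's problem. For $1<k<n$, Guan and Ma \cite{GM} found a sufficient condition for solvability, and Guan, Ma and Zhou \cite{GMZ} constructed admissible solutions. Both results require two derivatives of $f$.

At the two ends of the range, every weak solution with $f\in C^\alpha$ belongs to $C^{2,\alpha}$. For $k=1$ this is Schauder theory. For $k=n$ it is a theorem of Caffarelli \cite{C1,C2}, whose proof depends on affine invariance. The intermediate equations are neither linear nor affine invariant, and for $k\ge3$ the equation $\sigma_k(D^2u)=f$ has singular local convex solutions with smooth positive $f$ \cite{U}.

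In this paper we show that such singularities never occur on a convex body, and obtain the full regularity theory for every $k$. We treat the more general \emph{mixed} problem
\begin{equation}\label{MCM}
S(K[k],K_1,\dots,K_{n-k};\cdot)=f\,dx ,
\end{equation}
where $S$ is the mixed area measure \cite{Sch}, $K[k]$ stands for $k$ copies of $K$, and the bodies $K_j$ are given. It reduces to \eqref{CM} when all $K_j$ are unit balls. See \cite{BHO} for recent work on its solvability.

\begin{theorem}\label{T1}
Let $1\le k\le n$. Suppose the support functions $h_j$ of $K_1,\dots,K_{n-k}$ are $C^2$ and satisfy $\nabla^2h_j+h_jI>0$. Let $K$ be a compact convex set satisfying \eqref{MCM}, where $0<\lambda\le f\le\Lambda$.
\begin{itemize}
\item[(i)] $K$ has interior points and is strictly convex, and its normal cones have dimension at most $n-k+1$. Moreover $h\in C^{1,\beta}(\S^n)\cap W^{2,1+\ve}(\S^n)$, where $\beta,\ve>0$ depend only on $n,k,\lambda,\Lambda$ and the $K_j$.
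\item[(ii)] If $f$ is continuous, then $h\in W^{2,p}(\S^n)$ for all $p<\infty$.
\item[(iii)] If $f\in C^\alpha$ and $h_j\in C^{2,\alpha}$, $0<\alpha<1$, then $h\in C^{2,\alpha}(\S^n)$. When the Steiner point of $K$ is the origin,
$$\|h\|_{C^{2,\alpha}(\S^n)}\le C\big(n,k,\alpha,\lambda,\|f\|_{C^\alpha},K_1,\dots,K_{n-k}\big).$$
\end{itemize}
\end{theorem}

Thus, for positive H\"older data, the geometric problem is equivalent to finding a classical solution with $\nabla^2h+hI\ge0$. The theorem does not decide for which $f$ a solution exists.

The same method applies to the other classical family of measures of a convex body. The curvature measure $C_{n-k}(K,\cdot)$ is carried by $\p K$. For smooth $K$, its density with respect to surface area is the normalized $k$-th mean curvature. The problem of prescribing it is studied in \cite{GLL}.

\begin{theorem}\label{T2}
Let $1\le k\le n$, and let $K\subset\R^{n+1}$ be a convex body with interior points. Suppose $C_{n-k}(K,\cdot)$ has a density $f$ with respect to surface area, and $0<\lambda\le f\le\Lambda$. Then the faces of $\p K$ have dimension at most $n-k$, and $\p K$ is of class $C^{1,\beta}\cap W^{2,1+\ve}$ for some $\beta,\ve>0$. If $f$ is continuous, $\p K$ is of class $W^{2,p}$ for all $p<\infty$. If $f\in C^\alpha$, $0<\alpha<1$, then $\p K$ is of class $C^{2,\alpha}$.
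\end{theorem}

Both theorems follow from two local results. Let $u$ be a convex function in an open convex set $\Om\subset\R^n$. Denote by $\mu_k[u]$ its $k$-Hessian measure \cite{TW1}, normalized to be $\binom nk^{-1}\sigma_k(D^2u)\,dz$ for smooth $u$. A \emph{contact set} of $u$ is the set where $u$ agrees with one of its supporting affine functions.

\begin{theorem}\label{T3}
Suppose that
\begin{equation}\label{H}
\lambda\,dz\le\mu_k[u]\le\Lambda\,dz\quad\text{in }\Om,\qquad 0<\lambda\le\Lambda .
\end{equation}
Then a contact set of dimension greater than $n-k$ has no extreme point in $\Om$.
\end{theorem}

For $k=n$ this is Caffarelli's localization theorem \cite{C1}. In the next statement $\cD$ is the mixed discriminant. The weak meaning of the equation is explained in Section 2.

\begin{theorem}\label{T4}
Assume \eqref{H}, and let $\Om_0$ be the set of points of $\Om$ which lie in no contact set of dimension greater than $n-k$. Then $\Om_0$ is open, and $u\in C^{1,\beta}_{loc}(\Om_0)\cap W^{2,1+\ve}_{loc}(\Om_0)$, where $\beta,\ve>0$ depend only on $n,k,\lambda,\Lambda$. Suppose also that
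\begin{equation}\label{E}
\cD\big(D^2u[k],A_1(z),\dots,A_{n-k}(z)\big)=f(z),
\end{equation}
where the matrices $A_j>0$ and the function $f>0$ are continuous. Then $u\in W^{2,p}_{loc}(\Om_0)$ for all $p<\infty$. If $A_j,f\in C^\alpha$, $0<\alpha<1$, then $u\in C^{2,\alpha}_{loc}(\Om_0)$.
\end{theorem}

The closest earlier results concern the equation $\sigma_k(D^2u)=f$. For $k=2$, Mooney \cite{M} proved strict $2$-convexity of convex solutions, and interior estimates for rough $f$ were obtained in \cite{ZZ1,CZZ,He,Ly1}. These estimates apply to \eqref{CM} with $k=2$ after homogeneous extension. For $k\ge3$, Lyu proved $W^{2,p}$ and $C^{2,\alpha}$ regularity for the Dirichlet problem \cite{Ly3}. He also proved it in the interior \cite{Ly2}, provided $u\in W^{2,k(k-1)/2}$ or $u\in C^{1,\beta}$ with $\beta>1-2/k$. Convex solutions are treated in \cite{CLZ} for $k=3$ and Lipschitz $f$, under strict $3$-convexity, and in \cite{Hu,ZZ2} for constant $f$. In particular, Zhou and Zhu \cite{ZZ2} use anisotropic rescaling and Monge-Amp\`ere measures on slices to exclude contact segments and to classify entire convex solutions. These two devices also appear below. To our knowledge, Theorem \ref{T1} is new for $3\le k\le n-1$ even when the $K_j$ are balls.

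Our starting observation is that the upper bound in \eqref{H} controls the Monge-Amp\`ere measure of $u$ on \emph{every} $k$-plane. A section of $u$ need not be balanced about its base point. By tilting the $k$-plane we show that it becomes balanced once it is cut off at the length of its $k$-th shortest axis. The resulting ellipsoids replace affine invariance. For the operators in \eqref{E} we do not have a Pogorelov estimate such as that of Chou and Wang \cite{CW}. We use instead a local maximum principle, which requires no differentiation of the equation.

Section 2 collects the properties of the operators. In Section 3 we study sections and prove Theorem \ref{T3}. Sections 4 and 5 contain the proof of Theorem \ref{T4}. Theorems \ref{T1} and \ref{T2} are proved in Section 6.

\section{Mixed Hessian measures}

The mixed discriminant is the symmetric multilinear form on symmetric $n\times n$ matrices with $\cD(M,\dots,M)=\det M$. Replacing each argument $M_i$ by $T^tM_iT$ multiplies it by $(\det T)^2$. On nonnegative matrices it is nonnegative, hence monotone. It is positive there exactly when one can choose a basis of $\R^n$ with one vector in the range of each $M_i$. See \cite[\S5.5]{Sch}.

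For $A=(A_1,\dots,A_{n-k})$ with $A_j\ge0$, put
$$P_A(M)=\cD(M[k],A_1,\dots,A_{n-k}).$$
By Alexandrov's inequality, $P_A^{1/k}$ is concave on $\{M\ge0\}$. If all $A_j>0$, then $P_A$ is a hyperbolic polynomial \cite{G}. In that case $P_A(N)\le P_A(M)$ whenever $N\le M$ and $N$ lies in the component $\Gamma$ of $\{P_A>0\}$ containing $I$.

Fix $\kappa\ge1$. Let $\cP$ be the compact family of all $P_A$ such that
$$\kappa^{-1}E\le A_j\le\kappa E\quad\text{for all }j,\qquad E=\operatorname{diag}(\ve_1,\dots,\ve_n),$$
for some numbers $\ve_i\in[0,1]$ with $\ve_k=\dots=\ve_n=1$. We write $L\cdot M=\tr(LM)$.

\begin{lemma}\label{L2.1}
Let $P\in\cP$ and $G=P^{1/k}$. Let $M\ge0$ satisfy $P(M)>0$, and put $L=DG(M)$.
\begin{itemize}
\item[(i)] $L\cdot M=G(M)$, and $L\cdot N\ge G(N)$ for all $N\ge0$.
\item[(ii)] $\sum_{i>k}L_{ii}\le C\sum_{i\le k}L_{ii}$.
\item[(iii)] If $M\le RI$ and $P(M)\ge1/R$, then $c_RI\le L\le C_RI$.
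\item[(iv)] If $\tr L\le R$, then $L\ge c_RI$.
\end{itemize}
The constants depend only on $n,k,\kappa$ and, where indicated, on $R$.
\end{lemma}

\begin{proof}
Part (i) follows from concavity and homogeneity. The form $L(\xi,\xi)$ is a positive multiple of $\cD(\xi\otimes\xi,M[k-1],A)$. By monotonicity, for $\xi=e_i$ the latter is comparable to
$$\sum_{|J|=k-1,\ i\notin J}\det M_J\prod_{l\notin J\cup\{i\}}\ve_l ,$$
where $M_J$ is a principal submatrix. Given $i>k$ and $J$, choose $j\le k$ outside $J$. Replacing $i$ by $j$ does not decrease the product. This proves (ii).

For (iii), it suffices by compactness to show $L(\xi,\xi)>0$ for $\xi\ne0$. All $A_j$ have the range $Y$ of $E$, and $\dim Y\ge n-k+1$. Since $P(M)>0$, there is a basis consisting of $k$ vectors $m_i$ in the range of $M$ and a basis of an $(n-k)$-dimensional subspace $Y_0\subset Y$. If $\xi\notin Y_0$, let $Y_1=Y_0+\R\xi$. Otherwise let $Y_1\subset Y$ be any $(n-k+1)$-dimensional subspace containing $Y_0$. In both cases $Y_1$ has a basis formed by $\xi$ and $n-k$ vectors of $Y$. It can be completed to a basis of $\R^n$ by $k-1$ of the $m_i$. Hence $L(\xi,\xi)>0$.

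Finally, $P(I)\ge c$ on $\cP$, and $P$ is affine along rank one directions. So (iii), applied at $I$, gives $P(I+s\xi\otimes\xi)\ge cs$ for $|\xi|=1$ and $s>0$. By (i), $(cs)^{1/k}\le R+sL(\xi,\xi)$. Taking $s$ large proves (iv).
\end{proof}

Let $u$ be convex. For constant $A$, the measure $P_A[u]$ is obtained by polarizing the Monge-Amp\`ere measure of $su+\frac12\sum s_j\,z\cdot A_jz$ in $s,s_j\ge0$. It is the weak limit of $P_A(D^2u_m)\,dz$ for any smooth convex $u_m\to u$, and it is weakly continuous in $(u,A)$. Its absolutely continuous part has density $P_A(D^2u)$, where $D^2u$ is the Hessian in the sense of Alexandrov. These facts follow by polarization from those for the Monge-Amp\`ere measure \cite{Fi,TW2}.

For continuous $A_j(z)>0$ the same weak limit exists and has the same description of its absolutely continuous part. This follows by comparison with $(1\pm\delta)A_j(z_0)$ near each $z_0$. Equation \eqref{E} means $P_A[u]=f\,dz$. Note that $\mu_k[u]=P_{(I,\dots,I)}[u]$.

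\begin{lemma}\label{L2.2}
{\rm(i)} If $A$ is constant and $P_A[u]\ge a\,dz$, then every mollification $w$ of $u$ satisfies $P_A(D^2w)\ge a$.

{\rm(ii)} If $\mu_k[u]\le\Lambda\,dz$, then the restriction of $u$ to any affine $k$-plane has Monge-Amp\`ere measure at most $\binom nk\Lambda$ times Lebesgue measure on that plane.
\end{lemma}

\begin{proof}
The singular part of the distributional Hessian is nonnegative. So $D^2w$ is at least the mollification of the Alexandrov Hessian, and (i) follows from Jensen's inequality.

For (ii), write $z=(z',z'')\in\R^k\times\R^{n-k}$. For smooth convex functions, $\det D^2_{z'}u\le\sigma_k(D^2u)$. By approximation,
$$\int\chi_2(z'')\Big(\int\chi_1\,d\mathrm{MA}[u(\cdot,z'')]\Big)dz''\le\tbinom nk\Lambda\int\chi_1\int\chi_2$$
for nonnegative test functions $\chi_1(z')$, $\chi_2(z'')$. The inner integral is continuous in $z''$, so the bound holds on every slice.
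\end{proof}

\section{Sections of convex solutions}

In this section we assume \eqref{H}. Constants $c,C$ are \emph{universal} if they depend only on $n,k,\lambda,\Lambda$.

Let $\Om'$ be a ball with closure in $\Om$. For $z\in\Om'$, $p\in\p u(z)$ and $t>0$, put
$$u_z(y)=u(z+y)-u(z)-p\cdot y,\qquad S(z,t)=\{y\in\Om'-z:\ u_z(y)<t\}.$$
We suppress the dependence on $p$. Let $a_1\le\dots\le a_n$ be the semi-axes of the John ellipsoid of $S(z,t)$, with directions $e_1,\dots,e_n$. Then $S(z,t)$ has width at most $2na_i$ in the direction $e_i$. Define
$$b_i=\min(a_i,a_k),\qquad Tx=\sum_{i=1}^n b_ix_ie_i,\qquad Q(z,t)=T(B_1).$$
Thus $Q(z,t)$ is an ellipsoid centred at the origin, whose $n-k+1$ longest semi-axes equal $a_k$.

\begin{lemma}\label{L3.1}
Let $y\in S(z,t/2)$. Suppose that $\overline{S(z,t)}\cap\overline{B_{3n^2a_k}(y)}\subset\Om'-z$. Then
\begin{equation}\label{bal}
ct^{k/2}\le b_1\cdots b_k\le Ct^{k/2},\qquad y+cQ(z,t)\subset S(z,t).
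\end{equation}
\end{lemma}

\begin{proof}
Let $y^0$ be the centre of the John ellipsoid, and let $w$ be a mollification of $u_z$, close to $u_z$. Since $0\le u_z\le t$ on the ellipsoid, the function $w(\eta)-2t\sum(\eta-y^0)_i^2/a_i^2$ attains its maximum over the ellipsoid at an interior point. Lemma \ref{L2.2}(i) then gives $\lambda\le(4t)^k(a_1\cdots a_k)^{-2}$. This is the upper bound for $b_1\cdots b_k$.

Let $e$ be $0$ or one of $e_{k+1},\dots,e_n$. For $x\in\R^k$ put
$$Jx=\sum_{i\le k}a_ix_ie_i+a_kx_ke,\qquad \mathcal O=\{x:\ y+Jx\in S(z,t)\}.$$
On $\overline{\mathcal O}$ we have $|x_i|\le2n$, hence $|Jx|\le3n^2a_k$. By the hypothesis, the convex function $\phi(x)=u_z(y+Jx)/t-1$ vanishes on $\p\mathcal O$. Also $\phi(0)\le-1/2$. By Lemma \ref{L2.2}(ii),
$$\mathrm{MA}[\phi]\le C(a_1\cdots a_k)^2t^{-k}\,dx .$$
Alexandrov's maximum principle \cite{Fi} now gives
$$1\le C\,\dist(0,\p\mathcal O)\cdot(a_1\cdots a_k)^2t^{-k}.$$
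Both factors on the right are bounded above, so both are bounded below. Therefore $S(z,t)$ contains $y\pm ca_ie_i$ for $i\le k$, and $y\pm ca_k(e_k+e_j)$ for $j>k$. The convex hull of these points contains $y+c'Q(z,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $u\ge0$, with contact set $\Sigma=\{u=0\}$. Suppose that $\dim\Sigma>n-k$ and that $\Sigma$ has an extreme point in $\Om$. Let $\Om'$ be a small ball about that point, and put $\Sigma'=\Sigma\cap\overline{\Om'}$. By Straszewicz's theorem, $\Sigma'$ has an exposed point $z_1\in\Om'$. Choose an affine function $\ell$ which attains its maximum over $\Sigma'$ only at $z_1$, and such that $\ell(z_1)>0$ and $\Sigma'\cap\{\ell\ge0\}\subset\Om'$. The set $\Sigma'\cap\{\ell>0\}$ contains a ball of dimension $n-k+1$. Let $\xi\ne0$ be a radius vector of this ball.

As $\delta\downarrow0$, the compact sets $X_\delta=\{u\le\delta\ell\}\cap\overline{\Om'}$ decrease to $\Sigma'\cap\{\ell\ge0\}$. So they lie in $\Om'$ for small $\delta$. Let $z_\delta$ minimize $u-\delta\ell$ on $\overline{\Om'}$. Then $z_\delta\in X_\delta$ and $\ell(z_\delta)\ge\ell(z_1)$, so $z_\delta\to z_1$.

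With $p=\delta D\ell$ and $t=(\delta\ell-u)(z_\delta)>0$, we have
$$z_\delta+S(z_\delta,t)=\{u<\delta\ell\}\cap\Om'\subset X_\delta .$$
Hence Lemma \ref{L3.1} applies with $y=0$. This set contains the ball chosen above. Consequently $|\xi|\le na_k$ and $|\xi\cdot e_i|\le2na_i$, and so $\xi\in CQ(z_\delta,t)$. By \eqref{bal}, $z_\delta\pm c\xi\in X_\delta$, with $c$ independent of $\delta$. In the limit $z_1\pm c\xi\in\Sigma'$. This is impossible, as $z_1$ is exposed.
\end{proof}

We now turn to the set $\Om_0$ of Theorem \ref{T4}. Let $z_0\in\Om_0$ and $\overline{B_{2\rho}(z_0)}\subset\Om$. From now on $S(z,t)$ is formed with $\Om'=B_\rho(z)$. There are $r\in(0,\rho]$ and $t_0>0$ such that
\begin{equation}\label{thin}
a_k\le\frac{\rho}{8n^2}\qquad\text{for all }z\in B_r(z_0),\ p\in\p u(z),\ t\le t_0 .
\end{equation}
Otherwise there would be $z_j\to z_0$ and $t_j\to0$ such that $z_j+S(z_j,t_j)$ contains a ball of dimension $n-k+1$ and fixed radius. A limit of these balls would lie in a contact set through $z_0$.

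By \eqref{thin}, Lemma \ref{L3.1} applies to all $y\in S(z,t/2)\cap B_{\rho/2}$. We use the word \emph{data} for the universal parameters together with $\rho,r,t_0$ and the Lipschitz constant of $u$ in $B_{2\rho}(z_0)$.

\begin{lemma}\label{L3.2}
Let $z\in B_r(z_0)$ and $0<s\le t\le t_0$.
\begin{itemize}
\item[(i)] Let $Q'\subset S(z,t)$ be an ellipsoid centred at $0$, whose $n-k+1$ longest semi-axes all equal $b'$. Then $b'\le na_k$ and $Q'\subset CQ(z,t)$.
\item[(ii)] For a universal $\gamma>0$,
\begin{equation}\label{scal}
c\,(s/t)\,Q(z,t)\subset Q(z,s)\subset C(s/t)^\gamma Q(z,t).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The ellipsoid $Q'$ lies in the $n$-fold dilate of the John ellipsoid, so $b'\le na_k$. Points $y\in Q'$ therefore satisfy $|y|\le na_k$ and $|y\cdot e_i|\le2na_i$. This proves (i).

By \eqref{bal} and convexity, $c(s/t)Q(z,t)\subset S(z,s)$ and $cQ(z,s)\subset S(z,t)$. So (i) gives the first inclusion in \eqref{scal}, and also
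\begin{equation}\label{mon}
Q(z,s)\subset CQ(z,t).
\end{equation}
Now let $s=2^{-m}t$ and $Q_s=Q(z,s)$. By \eqref{bal} and \eqref{mon}, there is a universal $c_1>0$ with
$$\big(S(z,2^{j-1}s)\cap B_{\rho/2}\big)+c_1Q_s\subset S(z,2^js),\qquad 1\le j\le m .$$
Writing $y=\frac{j-1}jy+\frac1jy$, we get $(jc_1Q_s)\cap B_{\rho/2}\subset S(z,2^js)$ by induction on $j$. Hence $\theta Q_s\subset S(z,t)$, where $\theta=\min\{mc_1,\ \rho/(2b_k(s))\}$. By (i) and \eqref{thin}, $\theta b_k(s)\le na_k(t)<\rho/2$. So $\theta=mc_1$, and (i) yields
$$Q(z,2^{-m}t)\subset (C/m)\,Q(z,t).$$
Fix $m$ with $C/m\le1/2$. Iterating and using \eqref{mon}, we obtain the second inclusion.
\end{proof}

In particular
\begin{equation}\label{size}
c't\le b_1\le b_k\le C't^\gamma ,
\end{equation}
where $c',C'$ depend on the data. Since $a_k=b_k\to0$ as $t\to0$, all contact sets through points of $B_r(z_0)$ have dimension at most $n-k$. Hence $\Om_0$ is open.

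In the rest of Sections 3--5, base points range over a compact subset of $B_r(z_0)$. Heights are taken so small, in terms of the data and this subset, that all points which occur remain in $B_r(z_0)$.

\begin{lemma}\label{L3.3}
$u\in C^{1,\beta}_{loc}(B_r(z_0))$ for a universal $\beta>0$.
\end{lemma}

\begin{proof}
Put $\tilde u=u+|z|^2$, so that $\tilde u_z(y)=u_z(y)+|y|^2$. Let $y\ne0$ be small and $t=2\tilde u_z(y)$. Then $y\in S(z,t)$, and $|y|\le\sqrt t\le Cb_k$ by \eqref{bal}. So $y\in CQ(z,t)$, and $-cy\in S(z,t)$. By convexity there is a universal $c_2\in(0,1)$ such that
\begin{equation}\label{dbl}
\tilde u_z(-c_2y)\le\tilde u_z(y).
\end{equation}

Define $\theta$ by $2\theta=c_2(1-\theta)$, and let $\phi(s)=\tilde u_z(sy)$. Choose a subgradient at $z'=z+\theta y$, and let $q$ be the corresponding slope of $\phi$ at $\theta$. Then $q\ge\phi(\theta)/\theta$. Applying \eqref{dbl} at $z'$ to the vector $(1-\theta)y$ gives
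$$\phi(1)-\phi(\theta)-(1-\theta)q\ \ge\ \phi(-\theta)-\phi(\theta)+2\theta q\ \ge\ \theta q .$$
Hence $\phi(1)\ge(1+1/\theta)\phi(\theta)$. In other words, $\tilde u_z(\theta y)\le\theta^{1+\beta}\tilde u_z(y)$, where $\theta^\beta=1/(1+\theta)$. By iteration, $0\le u_z(y)\le C'|y|^{1+\beta}$ for all base points and all subgradients. The lemma follows.
\end{proof}

Write $x=(x',x'')\in\R^k\times\R^{n-k}$, and introduce the normalized function
$$v_{z,t}(x)=u_z(Tx)/t .$$

\begin{lemma}\label{L3.4}
Let $R\ge1$, and let $t$ be small, depending also on $R$.
\begin{itemize}
\item[(i)] $v_{z,t}(0)=0$ and $0\le v_{z,t}\le C_R$ in $B_R$. Moreover $v_{z,t}\ge1$ at points of $B_R$ with $|x'|\ge3n^2$.
\item[(ii)] If $z'\in z+RQ(z,t)$, then $C_R^{-1}Q(z,t)\subset Q(z',t)\subset C_RQ(z,t)$.
\item[(iii)] If $u_z(y)\ge c_*|y|^2$ for all $y\in B_{r_*}$ in some $k$-dimensional subspace, then $u_z(y)\le C_*|y|^2$ for $|y|\le1/C_*$. Here $C_*$ depends only on $c_*,r_*$ and the data.
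\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{scal} and \eqref{bal}, $(R+1)Q(z,t)\subset S(z,Nt)$ for some $N=N(R)$. Together with the bound on the widths of $S(z,t)$, this proves (i).

In (ii), for $y\in Q(z,t)$ we have
$$u_{z'}(y)\le u(z'+y)+u(z'-y)-2u(z')\le2Nt .$$
So $Q(z,t)\subset S(z',3Nt)$, and Lemma \ref{L3.2} gives $Q(z,t)\subset C_RQ(z',t)$. Then $z\in z'+RC_RQ(z',t)$, and the other inclusion follows by symmetry.

In (iii), the subspace meets the span of $e_k,\dots,e_n$ nontrivially, for each height $s$. So it contains a point of $S(z,s)$ of length $cb_k(s)$. For small $s$ this forces $b_k\le C\sqrt{s/c_*}$. By \eqref{bal}, $b_1$ is then at least a constant times $\sqrt s$. Thus $S(z,s)$ contains a ball about $0$ with radius of that order.
\end{proof}

\section{Solutions with continuous data}

In this section $u$ also solves \eqref{E}, with $\kappa^{-1}I\le A_j\le\kappa I$ and $f$ continuous. Universal constants may now depend on $\kappa$. The data now include the moduli of continuity of $A_j$ and $f$.

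Freeze the coefficients at a point $\bar z$. On a small neighbourhood of $\bar z$, the measure $P_{A(\bar z)}[u]$ has density between $(1\pm\delta)f(\bar z)$, where $\delta\to0$ with the diameter of the neighbourhood. On the corresponding set, any normalized function $v=v_{z,t}$ satisfies
\begin{equation}\label{fr}
(1-\delta)g\,dx\le P[v]\le(1+\delta)g\,dx,\qquad g=f(\bar z)\,(b_1\cdots b_k)^2t^{-k}.
\end{equation}
Here $P=P_{\tilde A}$ and $\tilde A_j=b_k^{-2}T^tA_j(\bar z)T$. The point of the cut-off in the definition of $T$ is that $P\in\cP$, with $\ve_i=b_i^2/b_k^2$. Also $c\le g\le C$ by \eqref{bal}. We always assume $\delta\le1/2$.

The next lemma is a local maximum principle, in the spirit of the critical density estimate of Caffarelli and Guti\'errez \cite{CG}. The saddle-shaped barrier is of the kind used by Mooney \cite{M}.

\begin{lemma}\label{L4.1}
There are universal constants $R_0,c_0>0$ with the following property. Let $v=v_{z,t}$ satisfy \eqref{fr} in $B_{R_0}$. Let $w$ be smooth and convex in $B_{R_0}$, with $P(D^2w)\ge(1-\delta)g$. Suppose that $H>0$, $H\ge\delta$, and
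$$w-v\le H\ \text{ in }B_{R_0},\qquad (w-v)(0)\ge(1-c_0)H .$$
Then $|\{w-v\ge H/2\}\cap B_{R_0}|\ge c_0$.
\end{lemma}

\begin{proof}
Let $\varphi=\eta(1+N|x'|^2-|x''|^2)$. By Lemma \ref{L2.1}(ii), we can fix a universal $N$ such that
\begin{equation}\label{bar}
L\cdot D^2\varphi\ge\eta\tr L
\end{equation}
for all the matrices $L$ of that lemma. Put $R_1^2=1+9n^4N$, $\eta=1/(2R_1^2)$, and
$$Z=\{|x'|<3n^2,\ |x''|<R_1\}.$$
Choose $R_0$ with $\overline Z\subset B_{R_0}$. By Lemma \ref{L3.4}(i), $\varphi-v\le0$ on $\p Z$ and $\varphi-v\le1/2$ in $Z$. Consider
$$\Phi=(w-v)/H+\varphi-v .$$
Then $\Phi\le1$ on $\p Z$, and $\Phi(0)\ge1+\eta/2$ if $c_0\le\eta/2$.

Let $X$ be the set of points at which $\Phi(x)-y\cdot x$ attains its maximum over $\overline Z$, for some $|y|\le\eta/(4R_0)$. On $X$ we have $\Phi\ge1+\eta/4$. Hence $X$ is a compact subset of $Z$, and $w-v\ge H/2$ on $X$. Moreover $D\Phi(X)$ contains the ball of radius $\eta/(4R_0)$.

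We first check that $D\Phi|_X$ is Lipschitz, with a constant which will play no role. At $x_1\in X$, $\Phi$ lies below its tangent plane. Since $w$ is convex, this implies
$$(1+1/H)\big[v(x_1+\xi)-v(x_1)-Dv(x_1)\cdot\xi\big]\ge\eta N|\xi|^2$$
for small $\xi\in\R^k\times\{0\}$. By Lemma \ref{L3.4}(iii), $v$ exceeds its tangent plane at $x_1$ by at most $C_*|\xi|^2$ for all small $\xi\in\R^n$, uniformly on $X$. So the tangent planes $\ell_1,\ell_2$ of $\Phi$ at nearby points $x_1,x_2\in X$ satisfy
$$\ell_1(x)-\ell_2(x)\le C_*|x-x_1|^2\ \text{ near }x_1,\qquad \ell_1(x_2)\ge\ell_2(x_2),$$
with a new constant $C_*$. Evaluating at distance $|x_1-x_2|$ from $x_2$ gives $|D\ell_1-D\ell_2|\le4C_*|x_1-x_2|$, as required.

At almost every point of $X$, $Dv$ is differentiable, $D^2\Phi\le0$, and $P(D^2v)$ lies between $(1\pm\delta)g$. At such a point put $L=DG(D^2v)$. By Lemma \ref{L2.1}(i) and \eqref{bar},
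$$0\le-L\cdot D^2\Phi\le\frac{2\delta}Hg^{1/k}+2g^{1/k}-\eta\tr L\le C-\eta\tr L .$$
Thus $\tr L\le C$, and Lemma \ref{L2.1}(iv) gives $L\ge cI$. The same inequality now shows $|D^2\Phi|\le C$. By the area formula,
$$c\le|D\Phi(X)|\le\int_X|\det D^2\Phi|\le C|X| .$$
The lemma follows after decreasing $c_0$.
\end{proof}

Let $\zeta_\tau$ be a standard radial mollifier supported in $B_\tau$.

\begin{lemma}\label{L4.2}
There is a universal $R_2$ such that, if $v=v_{z,t}$ satisfies \eqref{fr} in $B_{R_2}$ with $\bar z=z$, then
$$0\le v*\zeta_\tau-v\le C\tau^2\quad\text{in }B_1,\qquad\text{whenever }\sqrt\delta\le\tau\le1 .$$
\end{lemma}

\begin{proof}
Put $\psi=v*\zeta_\tau-v$. Then $\psi\ge0$ by convexity, and $\psi\le C\tau$ in $B_2$ by Lemma \ref{L3.4}(i). Suppose $x\in B_2$ and $\psi(x)=N\tau^2$ with $N\ge C_2$, where $C_2$ is a large universal constant to be chosen. Note that $N\tau\le C$. We claim that there is a point $x^*$ with
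\begin{equation}\label{grow}
|x^*-x|\le C(C_2/N)^\gamma,\qquad \psi(x^*)\ge\psi(x)/(1-c_0).
\end{equation}

Let $z'=z+Tx$ and $\theta=C_2/N\le1$. By \eqref{scal} and Lemma \ref{L3.4}(ii),
\begin{equation}\label{sub}
c\theta\,Q(z,t)\subset Q(z',\theta t)\subset C\theta^\gamma Q(z,t).
\end{equation}
Pass to the coordinates of $\tilde v=v_{z',\theta t}$. If $R_2$ is large, $\tilde v$ satisfies \eqref{fr} in $B_{R_0+2}$, with the same $\bar z$ and $\delta$. The function $\psi/\theta$ becomes $w-\tilde v$, where $w=\tilde v*\tilde\zeta$. Here $\tilde\zeta$ is an even probability kernel, supported in a ball of radius
$$\tilde\tau=C\tau/\theta=CN\tau/C_2\le1 ,$$
provided $C_2$ is large. By Lemma \ref{L2.2}(i), $w$ satisfies the differential inequality in Lemma \ref{L4.1}. For a cut-off function $\chi$ equal to $1$ on $B_{R_0}$ and supported in $B_{R_0+1}$,
$$\int_{B_{R_0}}(w-\tilde v)\le\int\chi\,(w-\tilde v)=\int\tilde v\,(\chi*\tilde\zeta-\chi)\le C\tilde\tau^2 .$$

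If the claim fails, then by \eqref{sub} Lemma \ref{L4.1} applies with
$$H=\frac{N\tau^2}{(1-c_0)\theta}\ge\tau^2\ge\delta .$$
It gives $c_0H/2\le C\tilde\tau^2$. This says $N\theta\le C$, that is, $C_2\le C$. Choosing $C_2$ larger proves the claim.

Now start from a point of $B_1$ at which $N$ exceeds a large universal constant, and apply \eqref{grow} repeatedly. The values of $N$ grow geometrically, so the steps have total length less than $1$. The points stay in $B_2$ while $\psi$ tends to infinity, a contradiction.
\end{proof}

\begin{lemma}\label{L4.3}
Given $\epsilon>0$ and $R\ge1$, there is $t_1>0$, depending on $\epsilon,R$ and the data, such that the following holds for $t\le t_1$. Let $v=v_{z,t}$, and let $P,g$ be as in \eqref{fr} with $\bar z=z$. Then there is a quadratic form $q$ with $0\le D^2q\le CI$ and
$$\sup_{B_R}|v-q|\le\epsilon,\qquad |P(D^2q)-g|\le\epsilon,\qquad |\{|D^2v|>C\}\cap B_R|\le\epsilon .$$
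The constant $C$ is universal, and does not depend on $\epsilon$ or $R$.
\end{lemma}

\begin{proof}
Consider a sequence of solutions with the same data, points $z_j$, and heights $t_j\to0$. By Lemma \ref{L3.4}(i) we may assume that $v_j=v_{z_j,t_j}$ converges locally uniformly in $\R^n$ to a convex function $q$, and that $P_j\to P\in\cP$ and $g_j\to g$. By \eqref{size}, the numbers $\delta_j$ in \eqref{fr} tend to $0$ on each fixed ball. So $P[q]=g\,dx$. It suffices to show that $q$ is a quadratic form and that the third estimate holds for large $j$.

Fix a large $N$. Along a subsequence, $V_j=v_{z_j,Nt_j}$ converges to a solution $V$ of $P'[V]=g'dx$, where $P'\in\cP$ and $c\le g'\le C$. By Lemma \ref{L4.2}, $V*\zeta_\tau-V\le C\tau^2$ in $B_1$ for all $\tau\le1$. Dividing by $\tau^2$ and letting $\tau\to0$ gives $\Delta V\le C$. Hence $0\le D^2V\le CI$ in $B_1$. With $G'=(P')^{1/k}$, the operator
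$$M\mapsto\min\{DG'(M')\cdot M:\ 0\le M'\le CI,\ P'(M')=g'\}$$
is concave and uniformly elliptic, by Lemma \ref{L2.1}(iii). By Lemma \ref{L2.1}(i), it equals $(g')^{1/k}$ at $D^2V$ almost everywhere. The Evans-Krylov theorem \cite[Theorem 6.6]{CC} gives $\|V\|_{C^{2,\alpha_0}(B_{1/2})}\le C$ for a universal $\alpha_0>0$.

Since $V\ge0=V(0)$, we have $V\le C|x|^2$ in $B_{1/2}$. So for large $j$ the section $S(z_j,t_j)$ contains $cN^{-1/2}Q(z_j,Nt_j)$. By Lemma \ref{L3.2}(i),
\begin{equation}\label{inc}
cN^{-1/2}Q(z_j,Nt_j)\subset Q(z_j,t_j).
\end{equation}
By \eqref{bal}, the products of the first $k$ semi-axes of these two ellipsoids are comparable. So each pair of semi-axes is comparable, and so are the volumes. The reverse of \eqref{inc} therefore holds up to a universal factor. Thus $v_j(x)=NV_j(N^{-1/2}M_jx)$ with matrices $|M_j|\le C$. In the limit,
$$[D^2q]_{C^{\alpha_0}(B_{c\sqrt N})}\le CN^{-\alpha_0/2}.$$
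Letting $N\to\infty$, we see that $q$ is a quadratic polynomial. Since $q(0)=0$ and $0\le q\le C$ in $B_1$, it is a quadratic form with $0\le D^2q\le CI$.

Finally let $L_j=DG_j(D^2q)$, where $G_j=P_j^{1/k}$, and let $m_j$ be the measure $L_j\cdot D^2v_j$, formed with the distributional Hessian. By Lemma \ref{L2.1}(i), $m_j\ge(1-\delta_j)g_j^{1/k}dx$ on any fixed ball. On the other hand $m_j\to g^{1/k}dx$ weakly. Together these imply convergence in total variation on $B_R$. As $L_j\ge cI$ and $v_j$ is convex, $|D^2v_j|$ is at most a universal multiple of the density of $m_j$. The third estimate follows.
\end{proof}

\section{Second derivative estimates}

We now complete the proof of Theorem \ref{T4}. The openness of $\Om_0$ and the $C^{1,\beta}$ estimate were proved in Section 3. The covering argument below follows the method of \cite{C2,DFS} for the Monge-Amp\`ere equation.

\begin{proof}[Proof of the Sobolev estimates]
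At first we assume only \eqref{H}. Let $\nu$ be the distributional Laplacian of $u$, with singular part $\nu_{sing}$ and density $\Delta u$. Put $m(z,t)=t/b_1^2$.

In the coordinates of $v=v_{z,t}$ we have $\Delta u\le m\Delta v$, also as measures. So Lemma \ref{L3.4}(i) gives
\begin{equation}\label{mass}
\nu\big(z+RQ(z,t)\big)\le C_R\,m\,|Q(z,t)| .
\end{equation}
By Chebyshev's inequality, $D^2v\le CI$ on a subset of $B_1$ of at least half its measure. At the corresponding points, the $i$-th largest eigenvalue of $D^2u$ is at most $Ct/b_i^2$. Hence, by \eqref{bal},
$$\lambda\le C\Delta u\prod_{i=2}^k\frac t{b_i^2}\le C\,\frac{\Delta u}m$$
almost everywhere on this set. Therefore
\begin{equation}\label{half}
cm\le\Delta u\le Cm\quad\text{on at least half of }z+Q(z,t).
\end{equation}

Fix a small $t_1$ and use only the heights $t=2^{-i}t_1$, $i\ge0$. By \eqref{scal}, consecutive values of $m(z,t)$ are comparable. Let $B$ be a ball about $z_0$ of radius between $r/4$ and $r/2$. Let $s$ be large, so that $m(z,t_1)\le s$ on $B$, and let $E_s$ be the set of $z\in B$ with $m(z,t)>s$ for some $t$.

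If $z\in B\setminus E_s$, then $u_z(y)\le Cs|y|^2$ for small $y$, by \eqref{bal}. So the upper density of $\nu$ at $z$ is at most $Cs$. Consequently $\nu_{sing}$ vanishes on $B\setminus E_s$, and $\Delta u\le Cs$ almost everywhere there.

For $z\in E_s$ take the largest $t$ with $m(z,t)>s$. Then $s<m\le Cs$. From the sets $z+Q(z,t)$ select a maximal disjoint family $Q_i=z_i+Q(z_i,t_i')$, proceeding from larger heights to smaller ones. By \eqref{mon} and Lemma \ref{L3.4}(ii), the dilates $Q_i^*=z_i+RQ(z_i,t_i')$ cover $E_s$, for a universal $R$. By \eqref{size}, $t_i'\le C'/s$. So all $Q_i$ lie in the ball $B^+$ obtained by increasing the radius of $B$ by $C's^{-\gamma}$.

From \eqref{mass} and \eqref{half} we obtain, for a large universal $N$,
\begin{equation}\label{cov}
\nu_{sing}(B)+\int_{B\cap\{\Delta u>Ns\}}\Delta u\le Cs\sum_i|Q_i|\le C\int_{B^+\cap\{s/N<\Delta u\le Ns\}}\Delta u .
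\end{equation}
Letting $s\to\infty$ shows that $\nu_{sing}(B)=0$. Adding $C$ times the integral on the left to both sides of \eqref{cov} gives
$$\int_{B\cap\{\Delta u>Ns\}}\Delta u\le\frac C{1+C}\int_{B^+\cap\{\Delta u>s/N\}}\Delta u .$$
We iterate this along $s=N^{2j}s_1$. For large $s_1$ the increments of the radii have sum less than $r/4$. Hence $\Delta u\in L^{1+\ve}(B_{r/4}(z_0))$ for a universal $\ve>0$. By convexity, the same holds for $D^2u$.

Now assume \eqref{E} with continuous data, and let $\epsilon>0$. Choose $t_1$ as in Lemma \ref{L4.3}. Then $|Q_i^*\cap\{\Delta u>Ns\}|\le C\epsilon|Q_i|$, where $N$ is universal and independent of $\epsilon$. With \eqref{half} this gives
$$|B\cap\{\Delta u>Ns\}|\le C\epsilon\,|B^+\cap\{\Delta u>s/N\}| .$$
Given $p$, choose $\epsilon$ with $C\epsilon N^{2p}\le1/2$. The same iteration shows that $u\in W^{2,p}(B_{r/4}(z_0))$.
\end{proof}

For the last step we use Savin's small perturbation theorem \cite{Sa}, in the inhomogeneous form due to Lian and Zhang \cite[Theorem 1.2]{LZ}.

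\begin{lemma}\label{L5.1}
Let $0<\alpha<1$. Let $F(N,x)$ be continuous, and $C^1$ in $N$, with $F(0,x)=0$ and $\lambda_0I\le D_NF\le\Lambda_0I$ for $|N|\le2\rho_0$, $x\in B_1$. There are $\delta_0,C_0>0$, depending only on $n,\alpha,\rho_0,\lambda_0,\Lambda_0$ and the modulus of continuity of $D_NF(\cdot,0)$, with the following property. Let $\tilde f$ be continuous, and let $\psi\in C(\overline{B_1})$ solve $F(D^2\psi,x)=\tilde f$ in the viscosity sense, for test functions with $|D^2\varphi|\le\rho_0$. Suppose that
$$|\psi|\le\delta_0,\qquad|\tilde f(0)|\le\delta_0,\qquad|\tilde f(x)-\tilde f(0)|+|F(N,x)-F(N,0)|\le\delta_0|x|^\alpha$$
for $x\in B_1$ and $|N|\le\rho_0$. Then $|\psi(x)-\Pi(x)|\le C_0|x|^{2+\alpha}$ in $B_1$, for a quadratic polynomial $\Pi$ with coefficients bounded by $C_0$.
\end{lemma}

\begin{proof}[Proof of the $C^{2,\alpha}$ estimate]
Let $v=v_{z,t}$, and let $q$ be given by Lemma \ref{L4.3} with $R=2$. Put $M_0=D^2q$. We know that $v\in W^{2,p}(B_1)$ for $p>n$. It satisfies $P_x(D^2v)=g(x)$ almost everywhere, where $P_x$ and $g(x)$ are defined as in \eqref{fr} with $\bar z=z+Tx$. Since $|T|=b_k$, the coefficients of $P_x$ and the function $g$ have $C^\alpha$ seminorms at most $C'b_k^\alpha$. Set
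$$\psi=v-q,\qquad F(N,x)=P_x(M_0+N)-P_x(M_0),\qquad\tilde f(x)=g(x)-P_x(M_0).$$

Take $\epsilon$ and $t$ small. By Lemma \ref{L2.1}(iii), there is a universal $\rho_0$ such that, for $|N|\le2\rho_0$, we have $P_x(M_0+N)>0$ and $cI\le D_NF\le CI$. The segment from $M_0$ to $I$ lies in $\{P_x>0\}$ by concavity. So these matrices $M_0+N$ belong to the cone $\Gamma$ of $P_x$.

Suppose that $\varphi$ touches $\psi$ from below at $x_0$, and $|D^2\varphi|\le\rho_0$. By Bony's maximum principle \cite{Bo}, there are points $x_i\to x_0$ at which the equation holds and
$$D^2v(x_i)\ge M_0+D^2\varphi(x_0)-o(1)I .$$
Monotonicity on $\Gamma$ gives $F(D^2\varphi(x_0),x_0)\le\tilde f(x_0)$. The case of touching from above is the same, using monotonicity on nonnegative matrices. So $\psi$ is a viscosity solution.

By Lemma \ref{L4.3} and \eqref{size}, the smallness hypotheses of Lemma \ref{L5.1} hold if we fix first $\epsilon$, and then $t$, small enough. This height $t$ does not depend on $z$, and $T,T^{-1}$ are bounded by \eqref{size}. Thus at each base point $z$ there is a quadratic polynomial $\Pi_z$ with bounded coefficients such that $|u(z+y)-\Pi_z(y)|\le C'|y|^{2+\alpha}$ for $|y|\le c'$. The constants do not depend on $z$. Hence $u\in C^{2,\alpha}$ near $z_0$, with a bound in terms of the data and the $C^\alpha$ norms of $A_j$ and $f$.
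\end{proof}

\section{Regularity of convex bodies}

\begin{proof}[Proof of Theorem \ref{T1}]
Given a point of $\S^n$, rotate it to $e_{n+1}$. Extend the support functions to be homogeneous of degree one, and put
$$u(z)=h(z,1),\qquad u_j(z)=h_j(z,1),\qquad z\in\R^n .$$
In the chart $x=(z,1)/\sqrt{1+|z|^2}$, the surface area measure of $K$ is $\sqrt{1+|z|^2}\,\mathrm{MA}[u]$. By polarization, \eqref{MCM} becomes
$$\cD(D^2u[k],D^2u_1,\dots,D^2u_{n-k})=(1+|z|^2)^{-\frac{n+2}2}f(x)$$
in the weak sense of Section 2. The matrices $D^2u_j$ are continuous and positive definite. So \eqref{H} holds on every bounded ball, with suitable constants.

We first show that $K$ has interior points. The subdifferential $\p u(0)$ is a copy of the face of $K$ with normal $e_{n+1}$. If it had dimension at least $k$, the restriction of $u$ to some $k$-plane would have an atom in its Monge-Amp\`ere measure. This is excluded by Lemma \ref{L2.2}(ii). If $K$ lay in a hyperplane, it would be one of its own faces, and so $\dim K<k$. The left side of \eqref{MCM} would then vanish, a contradiction.

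The normal cones of $K$ therefore contain no lines. The contact sets of $u$ are the intersections of these cones with $\{x_{n+1}=1\}$. They are closed convex sets without lines, so each has an extreme point. By Theorem \ref{T3}, each has dimension at most $n-k$. This gives the bound on the normal cones, and shows that $\Om_0=\R^n$. Theorem \ref{T4} now gives the regularity of $h$ in (i)--(iii). Differentiability of $h$ is equivalent to strict convexity of $K$.

It remains to prove the uniform bound. Let the Steiner point be the origin, so that $h\ge0$. Write $\mathcal K=(K_1,\dots,K_{n-k})$, and let $B$ be the unit ball. The Alexandrov-Fenchel inequality \cite{Sch} gives
$$V(K[k+1],\mathcal K)^k\,V(B[k+1],\mathcal K)\le V(K[k],B,\mathcal K)^{k+1}.$$
Hence $\lambda\int h\le\int hf\le C(\int f)^{(k+1)/k}$, and the mean width of $K$ is bounded. By Blaschke's selection theorem and the weak continuity of mixed area measures, the normalized solutions of \eqref{MCM} with $\lambda\le f\le\Lambda$ form a compact family.

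We claim that \eqref{thin} holds with $z_0=0$, $\rho=r=1$ and a single $t_0$, for all members of this family and all charts. If not, the argument following \eqref{thin} would produce a limit body in the family with a contact set of dimension greater than $n-k$. We have just excluded this. So the data in Sections 3--5 are uniformly controlled, and the estimate in (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Near any of its points, $\p K$ is the graph of a Lipschitz convex function $u$. For smooth $u$, the curvature measure in these coordinates is
\begin{equation}\label{curv}
(1+|Du|^2)^{-\frac{k+1}2}\,\cD\big(D^2u[k],(I+Du\otimes Du)[n-k]\big)\,dz .
\end{equation}
This is comparable to $\mu_k[u]$, with constants depending on the Lipschitz bound. Curvature measures are weakly continuous \cite{Sch}. Approximating $K$ by smooth convex bodies, we find that $u$ satisfies \eqref{H} locally.

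The intersection of $K$ with a supporting hyperplane is compact, and so has an extreme point. Theorem \ref{T3}, applied in a chart around that point, shows that this intersection has dimension at most $n-k$. Hence $\Om_0$ is the whole domain in every chart, and $u\in C^{1,\beta}\cap W^{2,1+\ve}$ locally.

The gradients of the approximating functions now converge locally uniformly. By \eqref{curv}, $u$ solves \eqref{E} with $A_j=I+Du\otimes Du$ and right hand side $(1+|Du|^2)^{(k+2)/2}f$. If $f$ is continuous, Theorem \ref{T4} gives $u\in W^{2,p}_{loc}$ for all $p$. In particular $Du\in C^\alpha_{loc}$ for every $\alpha<1$. If $f\in C^\alpha$, a further application of Theorem \ref{T4} gives $u\in C^{2,\alpha}_{loc}$.
\end{proof}

We close with some remarks on the scope of the results.

\vskip10pt
\noindent{\bf Remark 6.1.}
The dimension $n-k$ in Theorem \ref{T3} is optimal. For $k<n$, the function $|z'|^2+(|z''|-1)_+^4$ on $\R^k\times\R^{n-k}$ satisfies \eqref{H} locally, and has a compact contact set of dimension $n-k$.

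For H\"older data, $\Om_0$ is exactly the set of points near which $u$ is $C^2$. Indeed, at such a point $D^2u$ has rank at least $k$, and it vanishes along the contact set. Urbas' examples \cite{U} show that $\Om_0\ne\Om$ can occur for local solutions when $k\ge3$.

\vskip10pt
\noindent{\bf Remark 6.2.}
Theorem \ref{T1} concerns the support function. When $k<n$, the matrix $\nabla^2h+hI$ has rank at least $k$ but may be singular, so we make no claim that $\p K$ is smooth. The linearized equation is nevertheless elliptic, by Lemma \ref{L2.1}(iii). By Schauder theory, $f\in C^{m,\alpha}$ and $h_j\in C^{m+2,\alpha}$ imply $h\in C^{m+2,\alpha}$.

\vskip10pt
\noindent{\bf Remark 6.3.}
In the $L_p$ Christoffel-Minkowski problem \cite{HMS,GX,LWW}, the density in \eqref{CM} is $fh^{p-1}$. If the origin is an interior point of $K$, then $h^{p-1}$ is positive and Lipschitz. Theorem \ref{T1} therefore shows that, for every real $p$, every $k$ and every positive $f\in C^\alpha$, all such weak solutions belong to $C^{2,\alpha}(\S^n)$.

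\begin{thebibliography}{99}

\bibitem{B69} C. Berg, Corps convexes et potentiels sph\'eriques, Mat.-Fys. Medd. Danske Vid. Selsk. 37 (1969).

\bibitem{Bo} J.-M. Bony, Principe du maximum dans les espaces de Sobolev, C. R. Acad. Sci. Paris S\'er. A 265 (1967), 333--336.

\bibitem{BHO} L. Brauner, G. C. Hofst\"atter, O. Ortega-Moreno, The Christoffel problem for the disk area measure, arXiv:2508.09800.

\bibitem{C1} L. A. Caffarelli, A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity, Ann. of Math. 131 (1990), 129--134.

\bibitem{C2} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation, Ann. of Math. 131 (1990), 135--150.

\bibitem{CC} L. A. Caffarelli, X. Cabr\'e, Fully nonlinear elliptic equations, Amer. Math. Soc., 1995.

\bibitem{CG} L. A. Caffarelli, C. E. Guti\'errez, Properties of the solutions of the linearized Monge-Amp\`ere equation, Amer. J. Math. 119 (1997), 423--465.

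\bibitem{CLZ} R. Chen, Y. Liu, X. Zhou, Regularity for convex viscosity solutions of $\sigma_3$ equation, arXiv:2608.26503.

\bibitem{CZZ} R. Chen, X. Zhou, R. Zhu, Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation, arXiv:2608.29484.

\bibitem{CW} K.-S. Chou, X.-J. Wang, A variational theory of the Hessian equation, Comm. Pure Appl. Math. 54 (2001), 1029--1064.

\bibitem{DFS} G. De Philippis, A. Figalli, O. Savin, A note on interior $W^{2,1+\ve}$ estimates for the Monge-Amp\`ere equation, Math. Ann. 357 (2013), 11--22.

\bibitem{Fi} A. Figalli, The Monge-Amp\`ere equation and its applications, European Math. Soc., 2017.

\bibitem{F67} W. J. Firey, The determination of convex bodies from their mean radius of curvature functions, Mathematika 14 (1967), 1--13.

\bibitem{G} L. G\aa rding, An inequality for hyperbolic polynomials, J. Math. Mech. 8 (1959), 957--965.

\bibitem{GLL} P. Guan, J. Li, Y. Y. Li, Hypersurfaces of prescribed curvature measure, Duke Math. J. 161 (2012), 1927--1942.

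\bibitem{GM} P. Guan, X.-N. Ma, The Christoffel-Minkowski problem I, Invent. Math. 151 (2003), 553--577.

\bibitem{GMZ} P. Guan, X.-N. Ma, F. Zhou, The Christoffel-Minkowski problem III, Comm. Pure Appl. Math. 59 (2006), 1352--1376.

\bibitem{GX} P. Guan, C. Xia, $L^p$ Christoffel-Minkowski problem: the case $1<p<k+1$, Calc. Var. Partial Differential Equations 57 (2018), Paper 69.

\bibitem{He} R. He, Gradient estimates for Hessian equations with measure data, arXiv:2610.38846.

\bibitem{HMS} C. Hu, X.-N. Ma, C. Shen, On the Christoffel-Minkowski problem of Firey's $p$-sum, Calc. Var. Partial Differential Equations 21 (2004), 137--155.

\bibitem{Hu} X. Hu, Sharp Hausdorff bounds for the interior singular set of convex $k$-Hessian solutions, arXiv:2607.28988.

\bibitem{LWW} Q.-R. Li, D. Wan, X.-J. Wang, The Christoffel problem by the fundamental solution of the Laplace equation, Sci. China Math. 64 (2021), 1599--1612.

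\bibitem{LZ} Y. Lian, K. Zhang, Pointwise regularity for locally uniformly elliptic equations and applications, arXiv:2405.07199.

\bibitem{Ly1} Y. Lyu, Interior $W^{2,p}$ regularity for the sigma-2 equation, arXiv:2609.08297; $C^{1,\alpha}$ and $W^{2,1+\ve}$ regularity for the 2-Hessian equation, arXiv:2610.35839.

\bibitem{Ly2} Y. Lyu, Interior $W^{2,p}$ regularity for the $k$-Hessian equation, arXiv:2611.25242.

\bibitem{Ly3} Y. Lyu, Global $W^{2,p}$ and $C^{2,\alpha}$ regularity for the $k$-Hessian equation, arXiv:2611.24819.

\bibitem{M} C. Mooney, Strict 2-convexity of convex solutions to the quadratic Hessian equation, Proc. Amer. Math. Soc. 149 (2021), 2473--2477.

\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Sch} R. Schneider, Convex bodies: the Brunn-Minkowski theory, 2nd ed., Cambridge Univ. Press, 2014.

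\bibitem{TW1} N. S. Trudinger, X.-J. Wang, Hessian measures I, Topol. Methods Nonlinear Anal. 10 (1997), 225--239.

\bibitem{TW2} N. S. Trudinger, X.-J. Wang, The Monge-Amp\`ere equation and its geometric applications, Handbook of geometric analysis I, Int. Press, 2008, 467--524.

\bibitem{U} J. Urbas, On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations, Indiana Univ. Math. J. 39 (1990), 355--382.

\bibitem{ZZ1} X. Zhou, R. Zhu, Interior $C^{2,\alpha}$ regularity for convex solutions of the 2-Hessian equation, arXiv:2608.24604.

\bibitem{ZZ2} X. Zhou, R. Zhu, Rigidity for convex entire solutions to the $k$-Hessian equation, arXiv:2609.20445.

\end{thebibliography}

\end{document}
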